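\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Prop}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Rem}[Theorem]{Remark}
\newtheorem{Exa}[Theorem]{Example}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}\def\C{\mathbb{C}}\def\F{\mathbb{F}}
\def\Prob{\mathbb{P}}\def\Erw{\mathbb{E}}
\def\cO{\mathcal{O}}\def\cP{\mathcal{P}}\def\cS{\mathcal{S}}\def\cH{\mathcal{H}}
\def\hex{h_{\rm ex}}\def\eps{\varepsilon}\def\HS{{\rm HS}}
\DeclareMathOperator{\Aff}{Aff}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Absolute continuity of perpetuities in Markovian environment:\\ the sharp threshold for similarities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

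\begin{abstract}
Let $Z_\infty=\sum_{n\ge1}A_1\cdots A_{n-1}B_n$ be a nondegenerate perpetuity in $\R^d$, where $d=3$ or $d\ge5$. Its coefficients take finitely many values and are modulated by an ergodic Markov chain with countable state space. The $A_n$ are similarities that contract on average, and their rotation parts generate a dense subgroup of $SO(d)$. The law of $Z_\infty$ is singular if the entropy rate $h$ of the iterated maps is less than $-\Erw\log|\det A_1|$. We prove the converse for algebraic coefficients: the law is absolutely continuous as soon as $h>-\Erw\log|\det A_1|$. If the entropy rate of the rotations alone exceeds this threshold, then the contraction ratios and the $B_n$ may be arbitrary reals. Exact overlaps are allowed. The result is new also for iid coefficients, that is, for self-similar measures, where absolute continuity for prescribed coefficients was known only far above the threshold.
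\end{abstract}

\noindent\textbf{AMS 2020 subject classifications:} 60H25 (28A80, 60B15, 60J10)

\noindent\textbf{Keywords:} perpetuity, Markov modulation, self-similar measure, absolute continuity, entropy, spectral gap

\section{Introduction}

This article is about the distributional type of the limit of iterated random affine maps
$$\Psi_n(x)=A_nx+B_n,\qquad x\in\R^d .$$
The maps are modulated by an ergodic Markov chain $(M_n)_{n\ge0}$ with countable state space $\cS$ and stationary law $\pi$. Thus they are independent given the chain, and the conditional law of $\Psi_n$ depends only on $(M_{n-1},M_n)$. Put $\Psi_{1:n}=\Psi_1\circ\dots\circ\Psi_n$ and $\Prob_i=\Prob(\cdot\,|M_0=i)$. The limit in question is the perpetuity
$$Z_\infty=\lim_{n\to\infty}\Psi_{1:n}(0)=\sum_{n\ge1}A_1\cdots A_{n-1}B_n .$$
For $d=1$, Alsmeyer and Buckmann \cite{AB} determined exactly when it exists, extending work of Vervaat \cite{Ve} and of Goldie and Maller \cite{GM}. The next question is whether it has a density. This is hardest for discrete coefficients, because any smoothness must then be produced by the iteration itself.

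Suppose that $A_n=\rho_nO_n$ with $\rho_n>0$ and $O_n\in SO(d)$. With $H$ denoting Shannon entropy, define
\begin{equation}\label{rates}
\chi=-\Erw_\pi\log\rho_1,\qquad h=\lim_{n\to\infty}\frac{H(\Psi_{1:n})}{n},\qquad h_O=\lim_{n\to\infty}\frac{H(O_1\cdots O_n)}{n}.
\end{equation}
All logarithms are to base 2. After $n$ steps there are about $2^{hn}$ relevant maps, each of which shrinks volume by about $2^{-d\chi n}$. So a density requires $h\ge d\chi$. Our goal is to show that $h>d\chi$ is sufficient.

\subsubsection*{The iid-case}

For iid coefficients, the law of $Z_\infty$ is a self-similar measure. It is of pure type (see \cite{AIR} for $d=1$), but deciding the type includes the problem of Erd\H os \cite{Er} on Bernoulli convolutions. On the line, absolute continuity above the threshold is known for typical parameters \cite{So,Sh,SSS}, and for certain algebraic parameters far above it \cite{Va}.

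For $d\ge3$ the closest results are the following. Hochman \cite{Ho} proved, under irreducibility and exponential separation, that the \emph{dimension} is $d$ above the threshold. Lindenstrauss and Varj\'u \cite{LV} obtained a smooth density when the rotations have a spectral gap and all $\rho_n$ are sufficiently close to $1$. Kittle and Kogler \cite{KK1} obtained a density when $h/\chi$ exceeds a large constant times a factor that depends on the separation rate of the maps. The recent advances \cite{OA,KK2} concern the dimension on the line, and \cite{ARW,JS} concern projections. To our knowledge, no earlier result gives a density for prescribed coefficients all the way down to $h=d\chi$.

\subsubsection*{The method}

We group the maps $\Psi_{1:n}$ into clusters of maps that differ by small isometries. For reasons of entropy, the limit law is invariant under these isometries up to a subexponential factor. If $h>d\chi$, the clusters are exponentially large, and we use them to build an averaging operator with exponentially small norm at all high frequencies. A singular law cannot be almost invariant under such an operator.

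Several ingredients come from earlier work. The reduction by return times is that of \cite{AB}. The rotations are treated by the method of Bourgain and Gamburd \cite{BG}, in the form given in \cite{BISG}. Collecting elements near the identity by pigeonholing goes back to \cite{BY}, and escape from subgroups by expansion at other places of a number field is used in \cite{SGV,BISG}. Magnifying small isometries into near-translations is a form of Hochman's linearization \cite{Ho}. Passing from rotations to isometries by comparing high with lower frequencies is an idea of \cite{LV}. Their estimate gives a norm $1-c$, whereas we need a norm that is exponentially small in $n$. Proposition \ref{spectral} provides this by a recursion for traces.

The article is organized as follows. Section \ref{prelim} collects preliminaries and Section \ref{main} states the results. Clusters are studied in Section \ref{clusters} and the spectral estimate is proved in Section \ref{spec}. Sections \ref{proof2} and \ref{proof1} contain the proofs of the theorems. Two auxiliary lemmas are given in the Appendix.

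\section{Preliminaries}\label{prelim}

Throughout, $d=3$ or $d\ge5$, so that $K=SO(d)$ is a simple Lie group. Let $D=\dim K$, and let $dR$ be the Haar probability measure on $K$. We write a similarity as $g(x)=\rho(g)O(g)x+b(g)$. The letters $C,c$ denote positive constants that may change from line to line and do not depend on $n$.

\subsection{Return times}

Let $\tau_N(i)$ be the $N$th return time to $i\in\cS$ and $\tau(i)=\tau_1(i)$. Under $\Prob_i$, the maps accumulated between successive returns are iid. We therefore work mostly in the following setting.

Let $\Gamma$ be a finitely generated group of similarities with $O(\Gamma)\subset K$, and let $|g|$ denote word length. Let $\mu$ be a probability measure on $\Gamma$ such that
\begin{equation}\label{standing}
\begin{aligned}
&\textstyle\sum_g\mu(g)|g|<\infty\quad\text{and}\quad\chi(\mu):=-\sum_g\mu(g)\log\rho(g)>0,\\
&O(\Gamma)\text{ has algebraic entries and }O(\supp\mu)\text{ generates a dense subgroup of }K,\\
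&\supp\mu\text{ has no common fixed point.}
\end{aligned}
\end{equation}
We call $\mu$ \emph{algebraic} if all $\rho(g)$ and $b(g)$, $g\in\Gamma$, are algebraic as well.

Let $g_1,g_2,\dots$ be iid with law $\mu$. For the word $w=(g_1,\dots,g_n)$ put $g_w=g_1\cdots g_n$, and write $\rho_w,O_w,b_w$ for its components. The limit $Z=\lim b_w$ exists a.s., and its law $\nu$ is the unique solution of $\nu=\sum_g\mu(g)g\nu$. We have $Z=g_wZ'$, where $Z'$ has law $\nu$ and is independent of $w$. The affine hull of $\supp\nu$ is invariant under $\supp\mu$, so it equals $\R^d$ by \eqref{standing}.

Fix $C_1>\Erw|g_1|$ and call $w$ \emph{short} if $\sum_k|g_k|\le C_1n$. A word is short with probability $1-o(1)$. On short words, $\rho_w$ takes only polynomially many values in $n$.

\subsection{Entropy}

Since $\Gamma$ grows at most exponentially, any random $g\in\Gamma$ satisfies
\begin{equation}\label{growth}
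H(g)\le C(1+\Erw|g|).
\end{equation}
Hence $H(\mu)<\infty$, and the variables $-n^{-1}\log\Prob(w)$ are uniformly integrable. This gives the following form of Fano's inequality.
\begin{itemize}
\item[(F)] Let $Y$ be a function of $w$. Suppose that, with probability $1-o(1)$, $Y$ lies in a set of at most $2^{\eps n}$ elements determined by a random variable $V$. Then $H(Y|V)\le\eps n+o(n)$.
\end{itemize}
Let $h(\mu)$ and $h_O(\mu)$ be the limits of $H(g_w)/n$ and $H(O_w)/n$, which exist by subadditivity. Let $h_F=I(g_1;Z)$, where $I$ is mutual information. Except in Theorem \ref{T1}, Example \ref{exa} and Section \ref{proof1}, we omit the argument $\mu$.

\begin{Lemma}\label{basic}
\begin{itemize}
\item[(a)] $\nu$ is either absolutely continuous or singular.
\item[(b)] $I(w;Z)=nh_F$, so $h_F\le h$. If $\nu$ is absolutely continuous, then $h_F=d\chi$.
\item[(c)] The limit $\hex=\lim H(O_w|Z)/n$ exists, and $\hex\ge h_O-h_F$.
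\end{itemize}
\end{Lemma}

\begin{proof}
(a) Both parts of the Lebesgue decomposition of $\nu$ solve the fixed-point equation, whose normalized solution is unique.

(b) The first claim is the chain rule. If $\nu$ has density $f$ and $Z=g_1Z'$, then
$$h_F=\Erw\log\big[\rho(g_1)^{-d}f(Z')/f(Z)\big].$$
The variable $\log f(Z')-\log f(Z)$ is integrable and is a difference of identically distributed variables. Its mean is therefore $0$.

(c) Put $a_n=H(g_w|Z,O_w)$ and $H_n=H(O_w)$. For a concatenation $ww'$ of lengths $n,n'$ we have $H(O_w|O_{ww'})=H_n+H_{n'}-H_{n+n'}$. Revealing $O_w$, $g_w$ and $g_{w'}$ in turn gives
$$a_{n+n'}\le H_n+H_{n'}-H_{n+n'}+a_n+a_{n'} .$$
So $a_n+H_n$ is subadditive and $a_n/n$ converges. Finally, $H(O_w|Z)=H(g_w)-nh_F-a_n$ and $H(O_w|Z)\ge H_n-nh_F$.
\end{proof}

\subsection{Algebraic rotations}\label{arith}

Let $\F\subset\C$ be a number field containing $\sqrt{-1}$ and the entries of $O(\Gamma)$. If $\mu$ is algebraic, let it also contain the $\rho(g)$ and the entries of the $b(g)$. Let $\cP$ be a finite set of absolute values of $\F$: one for each embedding into $\C$, and finitely many normalized non-archimedean ones. Let $\cO$ be the ring of $\cP$-integers. Then $\prod_{v\in\cP}|x|_v\ge1$ for $0\ne x\in\cO$, with equality for units.

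We take $\cP$ so large that all matrices considered below have entries in $\cO$. The entries of a matrix that comes from $g\in\Gamma$ are at most $C2^{C|g|}$ at every $v\in\cP$. We use three standard consequences of the product formula.
\begin{itemize}
\item[(P1)] If $|g|,|g'|\le\ell$, then $O(g)$ and $O(g')$ are either equal or at distance at least $2^{-C\ell}$. For algebraic $\mu$, the same holds for $b(g)/\rho(g)$ and $b(g')/\rho(g')$.
\item[(P2)] Let a basis of $\F^N$ have entries in $\cO$ that are at most $T\ge2$ at every $v\in\cP$. Then each standard basis vector is a linear combination of it with coefficients at most $T^C$ at every $v\in\cP$. (Use Cramer's rule.)
\item[(P3)] At most $CT^C$ elements of $\cO$ are at most $T$ at every $v\in\cP$.
\end{itemize}
We quote two theorems. Let $P_\delta$ be the uniform probability density on the $\delta$-ball of $K$ around $1$.

\begin{Theorem}[\cite{BG,BdS}]\label{gap}
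A dense subgroup of $K$ with algebraic entries has no almost invariant unit vectors in $L^2_0(K)$.
\end{Theorem}

\begin{Theorem}[{\cite[Cor.~4.2]{BISG}, in the form of \cite[Thm.~3.10]{Ko}}]\label{flat}
Given $c_1,c_2>0$, there are $\eps_0,C_0>0$ with the following property. Let $\eps<\eps_0$, and let $\sigma$ be a symmetric probability measure on the $\eps$-ball of $K$ around $1$. Suppose that, for all large $k$, $\sigma^{*k}$ gives mass at most $\eps^{c_2k}$ to the $\eps^{c_1k}$-neighbourhood of every proper closed connected subgroup. Then, for all small $\delta>0$,
$$\|\sigma^{*k}*P_\delta\|_2\le\delta^{-1/4}\qquad\text{whenever }k\ge C_0\,\frac{\log(1/\delta)}{\log(1/\eps)} .$$
\end{Theorem}

\begin{Lemma}\label{equi}
Let $u$ be a random word of length $m$. There is $c_0>0$ such that
$$\Big|\Erw\psi(O_u)-\int_K\psi\,dR\Big|\le C2^{-c_0m}\big(\|\psi\|_\infty+{\rm Lip}\,\psi\big).$$
If $f\ne0$ ranges over a fixed finite-dimensional space of polynomial functions on $K$, then $\Prob(f(O_u)=0)\le C2^{-cm}$ uniformly in $f$. In particular, $h_O>0$.
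\end{Lemma}

\begin{proof}
Suppose that convolution with the law of $O(g_1)$ has spectral radius $1$ on $L^2_0(K)$. Then it has approximate eigenvectors for an eigenvalue of modulus $1$. By uniform convexity, they are approximate eigenvectors of each $O(g)$, $g\in\supp\mu$. So they are almost invariant under the commutator subgroup of the group these rotations generate. That subgroup is dense, which contradicts Theorem \ref{gap}.

Hence the spectral radius is less than $1$, and the first claim follows on smoothing with $P_\delta$ for an exponentially small $\delta$. For the second, normalize $\|f\|_\infty=1$. Apply the first claim to $(1-|f|/\delta)^+$ and use the Remez-type bound $\int\mathbf 1_{\{|f|\le\delta\}}dR\le C\delta^c$.
\end{proof}

\section{Main results}\label{main}

\begin{Theorem}\label{T1}
Let $d=3$ or $d\ge5$. Suppose that the Markov-modulated maps $\Psi_n(x)=\rho_nO_nx+B_n$ take finitely many values, that $\chi>0$, and that the $O_n\in SO(d)$ have algebraic entries. Suppose further that, under $\Prob_i$ for some $i\in\cS$, the possible values of $O_1\cdots O_{\tau(i)}$ generate a dense subgroup of $SO(d)$ and $Z_\infty$ is not a.s.\ constant.

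Then the limits in \eqref{rates} exist under $\Prob_i$, and the following hold for the laws $\nu_j=\Prob_j(Z_\infty\in\cdot)$, $j\in\cS$.
\begin{itemize}
\item[(a)] If $h<d\chi$, then all $\nu_j$ are singular.
\item[(b)] If $h>d\chi$ and the $\rho_n$ and $B_n$ are algebraic, then all $\nu_j$ are absolutely continuous.
\item[(c)] If $h_O>d\chi$, then all $\nu_j$ are absolutely continuous, whatever the values of the $\rho_n$ and $B_n$.
\end{itemize}
\end{Theorem}

This follows from a rigidity statement: a singular limit retains all the entropy of the walk.

\begin{Theorem}\label{T2}
Suppose that $\mu$ satisfies \eqref{standing} and that $\nu$ is singular. Then $\hex=0$. If $\mu$ is algebraic, then moreover $h_F=h$.
\end{Theorem}

\begin{Exa}\label{exa}
Let $R_1,R_2\in SO(3)$ be the rotations by $\arccos(1/3)$ about two coordinate axes. They generate a dense subgroup, which is free \cite{Sw}. Fix $\rho\in(0,1)$ and $b\ne0$, and let the $\Psi_n$ be iid and equal to
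$$x\mapsto\rho R_1x\qquad\text{or}\qquad x\mapsto\rho R_2x+b$$
with probability $1/2$ each. Then $h=h_O=1$. So $Z_\infty$ has a density for \emph{every real} $\rho>2^{-1/3}$, and its law is singular for every $\rho<2^{-1/3}$. If the two maps are selected by a two-state Markov chain with positive transition probabilities and entropy rate $h$, then the critical value is $2^{-h/3}$.
\end{Exa}

\begin{Rem}
For algebraic $\mu$, Theorem \ref{T2} and Lemmas \ref{basic} and \ref{cells} give $h_F=\min\{h,d\chi\}$. By the entropy criterion of \cite{KV}, either $\nu$ has a density or $(\R^d,\nu)$ is the Poisson boundary of the walk. The algebraicity of the ratios and translations is used only through (P1).
\end{Rem}

\begin{Rem}
The borderline case $h=d\chi$ is not decided here. The dimensions $1$, $2$ and $4$ are excluded because Theorem \ref{flat} requires a simple group. In particular, nothing is claimed about Bernoulli convolutions.
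\end{Rem}

\section{Clusters}\label{clusters}

For $j\ge0$, let $c_j(w)$ be the pair formed by $\rho_w$ and the dyadic cube of side $2^{-j}$ in $\R^{d\times d}\times\R^d$ that contains $(O_w,b_w/\rho_w)$. Each value of $c_j$ splits into at most $2^{d^2+d}$ values of $c_{j+1}$. If $c_j(w)=c_j(w')$, then $\gamma=g_{w'}^{-1}g_w$ is an isometry with $\|O(\gamma)-1\|+|b(\gamma)|\le C2^{-j}$.

The first lemma is a version of the familiar relation between entropy and dimension; compare \cite{FH}.

\begin{Lemma}\label{cells}
For $c_0=c_0(w)$ we have $H(c_0|Z)=o(n)$, $H(c_0)=h_Fn+o(n)$ and $I(w;Z|c_0)=o(n)$. Moreover, $h_F\le d\chi$.
\end{Lemma}

\begin{proof}
Since $|b_w/\rho_w-Z/\rho_w|=|Z'|$, the first claim follows from (F). With probability $1-o(1)$, the word $w$ is short, $|b_w|\le n$ and $\rho_w\ge2^{-\chi n-o(n)}$. So (F) also gives $H(c_0)\le d\chi n+o(n)$.

Choose a function $\hat b$ of $c_0$ with $|\hat b-b_w|\le\sqrt d\,\rho_w$, and put $Y_k=(g_1\cdots g_{k-1})^{-1}\hat b$. Then
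$$|Y_k-g_k\cdots g_n(0)|\le\sqrt d\,\rho(g_k\cdots g_n).$$
Hence $(g_k,Y_k)$ converges in law to $(g_1,Z)$ whenever $n-k\to\infty$. By independence and the lower semicontinuity of mutual information,
$$H(c_0)=\sum_{k\le n}I(g_k;c_0|g_1,\dots,g_{k-1})\ge\sum_{k\le n}I(g_k;Y_k)\ge h_Fn-o(n).$$
On the other hand, $I(w;Z|c_0)=h_Fn-H(c_0)+H(c_0|Z)$ is nonnegative. All claims follow.
\end{proof}

For a finitely supported probability measure $\theta$ on isometries, put $I(\theta)=I(\gamma;\gamma Z)$, where $\gamma\sim\theta$ is independent of $Z$. Let $\check\theta$ be the law of $\gamma^{-1}$. A finite mixture
$$\sigma=\sum_\lambda p_\lambda\,\check\theta_\lambda*\theta_\lambda$$
is said to have \emph{cost} $\sum_\lambda p_\lambda I(\theta_\lambda)$. Lemma \ref{product} shows that $\nu$ is almost invariant under products of measures of small cost.

Such measures are obtained as follows. Let $\eta n\le j\le Cn$ for some fixed $\eta>0$, and put $m=\lfloor j/\chi\rfloor$. Let $w$ and $u$ be independent words of lengths $n$ and $m$, with $Z=g_wg_uZ'$. Let $\mathbf c$ be a function of $w$ that determines $c_j(w)$. For each of its values, choose a word with that value and call the corresponding product $g_{\mathbf c}$. Define the isometry
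\begin{equation}\label{gamma}
\gamma=g_u^{-1}g_{\mathbf c}^{-1}g_w\,g_u .
\end{equation}
Given a set $W$ of short words, let $\theta_{\mathbf c,u}$ be the law of $\gamma$ given $\mathbf c$, $u$ and $w\in W$.

Call $u$ \emph{typical} if it is short, $\rho_u=2^{-j+o(n)}$ and $|b_u|\le2^{o(n)}$. We fix the error terms so that $u$ is typical with probability $1-o(1)$. For typical $u$,
\begin{equation}\label{size}
\|O(\gamma)-1\|\le C2^{-j}\qquad\text{and}\qquad|b(\gamma)|\le2^{o(n)} .
\end{equation}

\begin{Lemma}\label{cost}
We have $I(w;Z|\mathbf c,u)=o(n)$, uniformly in $j$ and $\mathbf c$. Moreover,
$$\Erw\big[I(\theta_{\mathbf c,u})\,\big|\,w\in W\big]\le I(w;Z|\mathbf c,u)/\Prob(w\in W).$$
\end{Lemma}

\begin{proof}
Conditioning on a further function of $wu$ can only decrease the information between $wu$ and $Z$. Hence
$$I(w;Z|\mathbf c,u)\le H\big(c_0(wu)\,|\,\mathbf c,u\big)+I\big(wu;Z\,|\,c_0(wu)\big).$$
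The last term is $o(n)$ by Lemma \ref{cells}. Given $(\mathbf c,u)$, the ratio $\rho_{wu}$ is known, and
\begin{equation}\label{position}
b_{wu}/\rho_{wu}=(b_w/\rho_w+O_wb_u)/\rho_u
\end{equation}
lies in a known ball of radius $C2^{-j}(1+|b_u|)/\rho_u$. The expected $\log^+$ of this radius is $o(n)$, by the law of large numbers, the convergence of $b_u$ and uniform integrability. This proves the first claim. For the second, condition also on $\mathbf 1_W(w)$ and note that $\gamma Z'=(g_{\mathbf c}g_u)^{-1}Z$.
\end{proof}

The next lemma finds a range of scales in which the clusters branch.

\begin{Lemma}\label{window}
Suppose that one of the following holds.
\begin{itemize}
\item[(a)] $\hex>0$. In this case put $c_j^*=c_j(w)$.
\item[(b)] $\mu$ is algebraic, $\hex=0$ and $h>h_F$. In this case put $c_j^*=(c_j(w),O_w)$.
\end{itemize}
Then there are $\eta,\kappa,C>0$ with the following property. For every $a\in(0,1)$ and all large $n$, there is $j\in[\eta n,Cn]$ such that
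$$H(c^*_{j+l}|c^*_j)\ge\kappa l,\qquad\text{where }l=\lfloor an\rfloor .$$
\end{Lemma}

\begin{proof}
Let $Y=O_w$ in case (a) and $Y=g_w$ in case (b). In both cases, $H(c_0^*|Z)=o(n)$ and $H(Y|Z)/n$ has a positive limit. So $H(Y|c_0^*)\ge3cn$ for some $c>0$ and all large $n$. For small $\eta$ it follows that $H(Y|c^*_{\lceil\eta n\rceil})\ge2cn$.

By (P1), $c_j^*$ determines $Y$ among short words once $j\ge Cn$. For such $j$, (F) gives $H(Y|c_j^*)=o(n)$. Thus the refinement from level $\lceil\eta n\rceil$ to such a level has entropy at least $cn$. It consists of $O(n/l)$ steps of length $l$, and one of them is as claimed.
\end{proof}

\section{A spectral estimate for isometries}\label{spec}

For probability measures with densities $f_1,f_2$ relative to a common measure, let $\Aff=\int\sqrt{f_1f_2}$ be their Hellinger affinity. For a measure $\sigma$ on isometries and a unitary representation $\varpi$ of $K$, put $\varpi(\sigma)=\sum_\gamma\sigma(\gamma)\varpi(O(\gamma))$. Set
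$$L=10d+2\qquad\text{and}\qquad A=LD(D+2)+1 .$$

\begin{Prop}\label{spectral}
Let $\alpha\in(0,1/4]$ and $B\ge1$, and let $s_0>0$ be small in terms of $\alpha,B,d$. Let $\sigma_1$ and $\theta$ be finitely supported probability measures on isometries with $|b|\le1/(4s_0)$, and let $\sigma_1$ be symmetric. Suppose that
\begin{itemize}
\item[(i)] $\|\varpi(\sigma_1)\|\le s_0^A$ for all irreducible $\varpi$ outside a set with $\sum(\dim\varpi)^2\le B$;
\item[(ii)] $\|O-1\|\le s_0^A$ on $\supp\theta$, and $\theta(|b-x|\le s_0)\le s_0^{2\alpha}$ for all $x\in\R^d$.
\end{itemize}
Put $\omega=\sigma_1*\check\theta*\theta*\sigma_1$. Then every singular probability measure $\nu$ on $\R^d$ satisfies
$$\sum_\gamma\omega(\gamma)\Aff(\gamma\nu,\nu)\le s_0^{\alpha/8}.$$
\end{Prop}

\begin{proof}
In this proof, $C$ depends only on $d$. Put $B_1=B+1$.

\emph{Step 1: traces.} Let $\Delta\ge0$ be the Casimir operator of $K$, and let $N_\varpi^2$ be its eigenvalue on $\varpi$. Weyl's formula gives $\dim\varpi\ge cN_\varpi$. Let $E_N$ be the projection of $L^2(K)$ onto the components with $N_\varpi\le N$. Let $\cH_\delta=e^{-\delta^2\Delta}$, with kernel $p_\delta>0$. Then $p_\delta\le C\delta^{-D}$, $|\nabla p_\delta|\le C\delta^{-D-1}$ and $E_{1/\delta}\le e\,\cH_\delta$.

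For $\xi\in\R^d$, define a unitary representation of the isometries on $L^2(K)$ by
$$U_\xi(\gamma)f(R)=e^{i\langle R\xi,b(\gamma)\rangle}f(O(\gamma)^{-1}R).$$
The operator $U_\xi(\omega)$ is self-adjoint. Let $J(|\zeta|)=\int_Ke^{i\langle R\zeta,e_1\rangle}dR$, so that $|J(r)|\le\min\{1,C/r\}$. Let $(O,b)$ be the components of an isometry with law $\omega^{*2M}$. Computing the trace from the kernel gives
\begin{equation}\label{trace}
t(\xi,M,\delta):=\big\|U_\xi(\omega)^M\cH_\delta^{1/2}\big\|_\HS^2=\Erw\big[p_\delta(O)J(|\xi||b|)\big]\le t(0,M,\delta).
\end{equation}
By Fourier inversion,
\begin{equation}\label{inversion}
q(M,\delta,s):=\Erw\big[p_\delta(O)e^{-|b|^2/s^2}\big]=\frac{s^d}{(4\pi)^{d/2}}\int t(\xi,M,\delta)\,e^{-s^2|\xi|^2/4}\,d\xi .
\end{equation}
For $k\ge0$, put $M_k=2^k$, $s_k=s_0^{M_k}$, $\delta_k=s_k^L$ and $q_k=q(M_k,\delta_k,s_k)$. By (i) and Plancherel's formula,
\begin{equation}\label{rotflat}
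t(0,M_k,\delta)\le B+Cs_k^{2A}\delta^{-D}\le B_1\qquad\text{for }\delta\ge s_k^{2L(D+2)} .
\end{equation}
Splitting the expectation in \eqref{trace} according to whether $|b|\le s_k$, we obtain
\begin{equation}\label{bessel}
t(\xi,M_k,\delta_k)\le e\,q_k+CB_1s_k^{1/2}\qquad\text{for }|\xi|\ge s_k^{-3/2}.
\end{equation}

\emph{Step 2: the first scale.} An isometry with law $\omega^{*2}$ is a product $\gamma'\gamma_0\gamma''$ of independent factors, where $\gamma_0\sim\theta$ and $|b(\gamma'')|\le2/s_0$. Replace $O(\gamma_0)$ by $1$ in this product. By (ii), this changes each of $p_{\delta_0}(O)$ and $e^{-|b|^2/s_0^2}$ by at most $s_0$. After the replacement, the rotation no longer depends on $\gamma_0$. The conditional mean of $e^{-|b|^2/s_0^2}$ given $\gamma',\gamma''$ is then at most $Cs_0^{2\alpha}$. With \eqref{rotflat} we get
\begin{equation}\label{base}
q_0\le(B_1+1)(Cs_0^{2\alpha}+2s_0)\le s_0^\alpha .
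\end{equation}

\emph{Step 3: doubling.} We claim that
\begin{equation}\label{double}
q_{k+1}\le C_*\big(q_k^2+B_1^2s_k\big),\qquad\text{where }C_*=C_*(d)\ge1 .
\end{equation}
Write $s=s_k$, $M=M_k$, $\delta'=\delta_{k+1}$, $N=1/\delta_k$ and $N'=\delta'^{-D-2}$. Let $s^{-3/2}\le|\xi|\le s^{-3}$, and put $X=U_\xi(\omega)^M$ and $G=\cH_{\delta'}^{1/2}$. Note that $|b|\le M/s_0\le1/s$ on $\supp\omega^{*M}$. We split
$$X^2G=XE_NXG+X(E_{N'}-E_N)XG+X(1-E_{N'})XG .$$

The first term has Hilbert--Schmidt norm at most
$$\|XE_N\|\,\|E_NX\|_\HS\le\|XE_N\|_\HS^2\le e\,t(\xi,M,\delta_k).$$

For the second term, cover the range of $b$ by at most $Cs^{-5d}$ cubes $Q$ of side $s^4$. Let $\omega_Q$ be the restriction of $\omega^{*M}$ to $\{b\in Q\}$, viewed as a measure on $K$. Up to an operator of norm $Cs$, $X$ is a sum over $Q$ of convolution with $\omega_Q$ followed by multiplication by a function of modulus one. Let $N<N_\varpi\le N'$. By Plancherel's formula, the positivity of $p_{1/N'}$ and \eqref{rotflat},
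$$\dim\varpi\,\|\varpi(\omega_Q)\|^2\le C\|\omega_Q*p_{1/N'}\|_2^2\le C\,t(0,M,1/N')\le CB_1 .$$
Therefore
$$\|X(E_{N'}-E_N)\|\le Cs+Cs^{-5d}B_1^{1/2}N^{-1/2}\le CB_1^{1/2}s .$$
Since $\|XG\|^2_\HS\le B_1$, the second term has norm at most $CB_1s$.

For the third term, we use $\|\nabla Xf\|_2\le\|\nabla f\|_2+Cs^{-4}\|f\|_2$. Applied to an eigenbasis of $\Delta$, this gives
$$\|(1-E_{N'})XG\|_\HS\le N'^{-1}\|\Delta^{1/2}XG\|_\HS\le CN'^{-1}\delta'^{-1-D/2}\le Cs .$$

Together with \eqref{bessel}, the three bounds show that $t(\xi,2M,\delta')\le C(q_k^2+B_1^2s)$. Now use \eqref{inversion} with parameters $(2M,\delta',s^2)$. The regions $|\xi|<s^{-3/2}$ and $|\xi|>s^{-3}$ have Gaussian weight at most $Cs$, and there $t\le B_1$. This proves \eqref{double}.

For small $s_0$, \eqref{base} and \eqref{double} give $q_k\le s_k^{\alpha/2}/(2C_*)$ by induction. Every $\xi$ with $|\xi|\ge s_0^{-3/2}$ satisfies $s_k^{-3/2}\le|\xi|\le s_k^{-3}$ for some $k$, and then $|\xi|^2\le1/\delta_k$. By \eqref{bessel}, $\|U_\xi(\omega)^{M_k}E_{|\xi|^2}\|\le s_k^{\alpha/8}$. A self-adjoint operator $T$ and a unit vector $f$ satisfy $\|Tf\|^M\le\|T^Mf\|$. Hence
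\begin{equation}\label{highfreq}
\|U_\xi(\omega)E_{|\xi|^2}\|\le s_0^{\alpha/8}\qquad\text{for all }|\xi|\ge s_0^{-3/2}.
\end{equation}

\emph{Step 4: singular measures.} Let $F_r$ be the square root of the density of the convolution of $\nu$ with the centred Gaussian law of covariance $r^2\cdot1$. This smoothing commutes with isometries and does not decrease affinities. So
$$\Aff(\gamma\nu,\nu)\le\langle F_r\circ\gamma^{-1},F_r\rangle .$$
Given $\eps>0$, choose $T$ such that the restriction $F$ of $F_r$ to $\{|x|\le T\}$ satisfies $\|F-F_r\|_2\le\eps$ for all $r\le1$. Since $\nu$ is singular, $F_r\to0$ a.e.\ as $r\to0$. As $\|F\|_2\le1$, this implies $\|F\|_1\to0$. Thus the Fourier transform $\hat F$ tends to $0$ uniformly, while $\|\nabla\hat F\|_2\le T$.

For $\xi=\varrho e_1$, put $f_\varrho(R)=\hat F(R\xi)$. Replacing $F$ by $F\circ\gamma^{-1}$ replaces $f_\varrho$ by $U_\xi(\gamma)f_\varrho$. Moreover,
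$$\|(1-E_{\varrho^2})f_\varrho\|_2\le\varrho^{-2}\|\nabla f_\varrho\|_2\le C\varrho^{-1}\|(\nabla\hat F)(R\xi)\|_{L^2(dR)} .$$
Integrate in polar coordinates, and use \eqref{highfreq} for $\varrho\ge\varrho_0$, where $\varrho_0\ge s_0^{-3/2}$. This gives
$$\limsup_{r\to0}\sum_\gamma\omega(\gamma)\langle F_r\circ\gamma^{-1},F_r\rangle\le s_0^{\alpha/8}+CT/\varrho_0+2\eps .$$
Let $\varrho_0\to\infty$ and then $\eps\to0$.
\end{proof}

\section{Proof of Theorem \ref{T2}}\label{proof2}

We show first that $\hex>0$ forces absolute continuity. We then show that $\hex=0$ forces $h=h_F$ when $\mu$ is algebraic.

\subsection{The case $\hex>0$}

The next two lemmas supply the measures required by Proposition \ref{spectral}.

\begin{Lemma}\label{rotations}
Suppose that $\hex>0$. There is $c_3>0$ such that, for every large $n$, some finitely supported measure $\sigma$ of cost $o(n)$ satisfies $\|\varpi(\sigma)\|\le2^{-c_3n}$ for all but finitely many irreducible representations $\varpi$ of $K$.
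\end{Lemma}

\begin{proof}
Let $j=\lceil\eta n\rceil$, with $\eta>0$ small, and $\mathbf c=c_j(w)$. By Lemma \ref{cells}, $H(O_w|\mathbf c)\ge\hex n/2$. Lemma \ref{atoms} provides a set $W$ of short words, with probability bounded below, such that the atoms of $O_w$ given $\mathbf c$ and $W$ are at most $2^{-\hex n/6}$.

Let $\sigma$ be the mean of $\check\theta_{\mathbf c,u}*\theta_{\mathbf c,u}$, given that $w\in W$ and $u$ is typical. By Lemma \ref{cost}, its cost is $o(n)$. Its rotation part is
$$R=O_u^{-1}R_0O_u,\qquad R_0=O_{w'}^{-1}O_w,$$
where $w'$ is a conditionally independent copy of $w$. Here $R_0$ is independent of $u$ and has atoms at most $2^{-\hex n/6}$. Also, $R$ lies within $\eps:=C2^{-j}$ of the identity. We verify the hypothesis of Theorem \ref{flat} with constants independent of $n$.

\emph{Step 1: expansion of heights.} Let $\mathfrak k$ be the Lie algebra of $K$, and let $K$ act on $\End(\mathfrak k)$ by left multiplication through $\Ad$. Decompose all exterior powers of $\End(\mathfrak k)$ into irreducible summands. Since $K$ is split over $\F$, we may take these to be defined over $\F$ and absolutely irreducible. Let $(\phi,V)$ be one of the finitely many nontrivial summands. It has finite kernel and determinant $1$.

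Use maximum norms on $V$ and the corresponding operator norms. For $0\ne y\in V(\F)$, put $\Phi(y)=\prod_{v\in\cP}|y|_v$. Let $\Theta=\phi(R_0)$. Every $\|\Theta\|_v$ is at least $1$. By (P3) and the bound on the atoms, there is $\kappa_1>0$, independent of $\eta$, such that
\begin{equation}\label{height}
\prod_{v\in\cP}\|\Theta\|_v\ge2^{\kappa_1n}\qquad\text{with probability at least }1-2^{-cn}.
\end{equation}

Fix $\Theta$, $y$ and $v$. Consider the matrices $\phi(O_u)$, with $u$ short, for which
\begin{equation}\label{bad}
|\Theta\phi(O_u)y|_v\le2^{-C_2m}\|\Theta\|_v|y|_v .
\end{equation}
If they spanned $\End(V)$, then (P2) would give $|\Theta Ey|_v\le2^{(C-C_2)m}\|\Theta\|_v|y|_v$ for every matrix unit $E$. This is impossible if $C_2$ is a large constant, which does not depend on $\eta$. So these matrices lie in a hyperplane. By Burnside's theorem, the hyperplane does not contain $\phi(K)$. By Lemma \ref{equi}, \eqref{bad} therefore has probability at most $C2^{-cm}$.

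Outside these exceptional events, $\Phi(\phi(R)y)\ge2^{\kappa_1n-Cm}\Phi(y)$. Now fix $\eta$ so small that $Cm\le\kappa_1n/2$. Then, for some $c>0$ and all $y$, the ratio $\Phi(\phi(R)y)/\Phi(y)$ is at least $2^{cn}$ with probability at least $1-2^{-cn}$. It is always at least $2^{-Cn}$. Hence there are $z,c'>0$ such that
$$\Erw\,\Phi(\phi(R)y)^{-z}\le2^{-c'n}\,\Phi(y)^{-z}\qquad\text{for all }0\ne y\in V(\F).$$
Let $R^{(k)}$ be a product of $k$ independent copies of $R$. An eigenvalue in $\F$ of $\phi(R^{(k)})$ is a unit of $\cO$, so multiplication by it preserves $\Phi$. Iteration and Markov's inequality now give
\begin{equation}\label{eigen}
\Prob\big(y\text{ is an eigenvector of }\phi(R^{(k)})\big)\le2^{-c'nk}\qquad\text{for all }k\ge1 .
\end{equation}

\emph{Step 2: subgroups.} Let $K'$ be a proper closed connected subgroup of $K$. Then $\Ad K'$ preserves a proper nonzero subspace $\mathfrak h\subset\mathfrak k$. Choose unit vectors $x\in\mathfrak h$ and $x'\perp\mathfrak h$. Let $\mathcal A$ be the set of values of $R^{(k)}$ within $2^{-C_3nk}$ of $K'$. Let $\mathfrak a$ be the unital $\F$-algebra generated by $\Ad\mathcal A$.

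This algebra is spanned by products $Y$ of at most $D^2$ generators. Each such product satisfies $|\langle Yx,x'\rangle|\le C2^{-C_3nk}$ and has entries at most $2^{Cnk}$ at all $v\in\cP$. If $C_3$ is a large constant, (P2) shows that $\mathfrak a$ is not the full matrix algebra.

As $\Ad$ is absolutely irreducible and $1\in\mathfrak a$, the subspace $\mathfrak a$ is not invariant under $K$. It is invariant under $\mathcal A$. So a generator of its top exterior power has a nonzero component $y$ in one of the nontrivial summands $V$, and $y$ is an eigenvector of every element of $\mathcal A$. By \eqref{eigen}, $\Prob(R^{(k)}\in\mathcal A)\le2^{-c'nk}$. Since $\log(1/\eps)\sim\eta n$, this is the hypothesis of Theorem \ref{flat}, with $c_1,c_2$ independent of $n$.

\emph{Step 3: the gap.} Let $N_\varpi$ be large. Put $\delta=c/N_\varpi$, with $c$ so small that $\|\varpi(P_\delta)-1\|\le1/2$, and put $k=\lceil C_0\log(1/\delta)/\log(1/\eps)\rceil$. By the symmetry of $\sigma$, Theorem \ref{flat} and Plancherel's formula,
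$$\|\varpi(\sigma)\|^k\le2\delta^{-1/4}(\dim\varpi)^{-1/2}\le CN_\varpi^{-1/4}.$$
Hence $\limsup\|\varpi(\sigma)\|\le\eps^{1/(4C_0)}$ as $N_\varpi\to\infty$.
\end{proof}

\begin{Lemma}\label{translations}
Suppose that $\hex>0$. There are $\alpha\in(0,1/4]$, a sequence $l\to\infty$ and finitely supported measures $\theta_l$ on isometries such that $I(\theta_l)=o(l)$,
$$\|O-1\|\le2^{-Al}\ \text{ and }\ |b|\le2^{o(l)}\ \text{ on }\supp\theta_l,\qquad\sup_x\theta_l\big(|b-x|\le2^{-l}\big)\le2^{-2\alpha l}.$$
\end{Lemma}

\begin{proof}
Apply Lemma \ref{window}(a) with a fixed $a<\min\{1,\eta/A\}$, and let $\mathbf c=c_j(w)$. Choose $d+1$ affinely independent points of $\supp\nu$ and small neighbourhoods of them. By Lemma \ref{cost} and Markov's inequality, there are typical words $u_0,\dots,u_d$ such that $b_{u_k}$ lies in the $k$th neighbourhood and $I(w;Z|\mathbf c,u=u_k)=o(n)$.

Let $Q_k$ be the dyadic cube of side $2^{-l}$ containing $b_{wu_k}/\rho_{wu_k}$. By \eqref{position}, the cubes $Q_0,\dots,Q_d$ determine $(O_w,b_w/\rho_w)$ up to an error $2^{-j-l+o(n)}$. Hence
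$$\sum_{k=0}^dH(Q_k|\mathbf c)\ge H(c_{j+l}|c_j)-o(n)\ge\kappa l-o(n).$$
So $H(Q_k|\mathbf c)\ge\kappa l/(d+2)$ for some $k$. Take $W$ from Lemma \ref{atoms} for this $Q_k$. Since $\Prob(w\in W)$ is bounded below, some value of $\mathbf c$ has $I(\theta_{\mathbf c,u_k})=o(n)$. Put $\theta_l=\theta_{\mathbf c,u_k}$.

The bounds on the support follow from \eqref{size}. Given $\mathbf c$, the vector $b(\gamma)$ is the image of $b_{wu_k}/\rho_{wu_k}$ under a fixed isometry. So every ball of radius $2^{-l}$ has mass at most $C2^{-\kappa l/(3(d+2))}$.
\end{proof}

Suppose now that $\hex>0$ and that $\nu$ is singular. Take $\alpha$ and $\theta_l$ from Lemma \ref{translations}. Next \emph{fix} $n$ so large that the measure $\sigma$ of Lemma \ref{rotations} has cost $I_\sigma\le\alpha c_3n/(32A)$. Let $B\ge1$ bound $\sum(\dim\varpi)^2$ over its finitely many exceptional representations.

For large $l$, put $s_0=2^{-l}$, $k=\lceil Al/(c_3n)\rceil$ and $\sigma_1=\sigma^{*k}$. The translations in $\supp\sigma_1$ have length $O(l)$, so Proposition \ref{spectral} applies to $\sigma_1$ and $\theta_l$. Combining it with Lemma \ref{product}, we obtain
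$$2^{-\alpha l/16-o(l)}\le2^{-2kI_\sigma-I(\theta_l)}\le\sum_\gamma\omega(\gamma)\Aff(\gamma\nu,\nu)\le2^{-\alpha l/8}.$$
This is false for large $l$. Hence a singular $\nu$ has $\hex=0$.

\subsection{The case $\hex=0$}

Let $\mu$ be algebraic, and suppose that $\hex=0$ and $h>h_F$. The clusters now consist of exact translations. We show that these spread $Z$ out even when its rotations are known, which is incompatible with $\hex=0$. The use of spherical averages follows Mattila \cite{Ma}.

Take $\eta,\kappa$ from Lemma \ref{window}(b) and $c_0$ from Lemma \ref{equi}. Put $\beta=c_0\eta/(8\chi^2)$ and fix $a<\min\{1,h_O\beta/(6d)\}$. Let $j,l$ be as in Lemma \ref{window}, and let $\mathbf c=c_j^*$. Take $W$ from Lemma \ref{atoms} for $Q=c^*_{j+l}$.

Write $Z=g_wg_uY$ and $Y=g_vZ''$, where $v$ is the word formed by the next $k=\lfloor\beta n\rfloor$ letters. Put $s=2^{-\chi k}$, so that $s^{-2}\le2^{c_0m/2}$.

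Since $\mathbf c$ determines $O_w$, the map $g_{\mathbf c}^{-1}g_w$ is the translation by some vector $T_0$ with $|T_0|\le C2^{-j}$. So \eqref{gamma} is the translation by $T=\rho_u^{-1}O_u^{-1}T_0$. The label $\lambda=(\mathbf c,\mathbf 1_W(w),u)$ determines $O_{wu}$. Lemma \ref{cost} and $\hex=0$ therefore give
\begin{equation}\label{tag}
I(T;Y+T|\lambda,O_v)\le I(w;Z|\lambda)+H(O_{wuv}|Z)=o(n).
\end{equation}
From now on, $(\lambda,T)$ is conditioned on the event that $w\in W$ and $u$ is typical. This event has probability bounded below, so the left side of \eqref{tag} remains $o(n)$.

\emph{Step 1: Fourier decay.} Put $\psi_{\mathbf c}(\zeta)=|\Erw[e^{i\langle\zeta,T_0\rangle}|\mathbf c]|^2$. This function is nonnegative and has Lipschitz constant at most $C2^{-j}$. Let $T_0'$ be a conditionally independent copy of $T_0$. By the choice of $W$, $|T_0-T_0'|\le2^{-j-l}$ has conditional probability at most $C2^{-\kappa l/3}$. Hence, for $\rho=2^{-j+o(n)}$,
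$$\int_K\psi_{\mathbf c}(R\xi/\rho)\,dR=\Erw\big[J(|\xi||T_0-T_0'|/\rho)\,\big|\,\mathbf c\big]\le C2^{-\kappa l/3}+2^{l+o(n)}/|\xi| .$$
By Lemma \ref{equi}, replacing $R$ by the unconditioned $O_u$ changes this by at most $2^{-c_0m+o(n)}(1+|\xi|)$. Now sum over the polynomially many values $\rho$ that $\rho_u$ takes on typical words. We obtain $c>0$ such that
\begin{equation}\label{decay}
\Erw\big|\Erw[e^{i\langle\xi,T\rangle}|\lambda]\big|^2=\Erw\,\psi_{\mathbf c}(O_u\xi/\rho_u)\le2^{-cn}\qquad\text{for }2^{3l}\le|\xi|\le s^{-2}.
\end{equation}

\emph{Step 2: sums of copies.} Fix an integer $r$ with $rc\ge d\chi\beta$, so that $2^{-rcn}\le s^d$. Let $(\lambda_p,T_p)$, $1\le p\le r$, be independent copies of $(\lambda,T)$, independent of $(Y,O_v)$. Put $\Lambda=(\lambda_1,\dots,\lambda_r)$ and $S=T_1+\dots+T_r$. Let $[S]$ be the cube containing $S$ in a grid of mesh $s$.

Let $S'$ be a copy of $S$ that is conditionally independent given $\Lambda$. By Fourier inversion and \eqref{decay},
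$$\Prob([S]=[S'])\le C\,\Erw e^{-|S-S'|^2/s^2}=Cs^d\int\Big(\Erw\big|\Erw[e^{i\langle\xi,T\rangle}|\lambda]\big|^2\Big)^re^{-s^2|\xi|^2/4}d\xi\le Cs^d2^{3dl}.$$
Jensen's inequality gives
\begin{equation}\label{spread}
H([S]\,|\,\Lambda)\ge d\chi k-3dl-C .
\end{equation}
On the other hand, the chain rule and data processing, used as in \cite{KV}, give
\begin{equation}\label{KVineq}
I(S;Y+S|\Lambda,O_v)\le r\,I(T;Y+T|\lambda,O_v)=o(n).
\end{equation}

\emph{Step 3: the contradiction.} With probability $1-o(1)$, the cell $c_0(v)$ locates $Y$ up to an error $s2^{o(n)}$. Also, $[S]$ takes at most $2^{Cn}$ values. So Fano's inequality gives $H([S]\,|\,Y+S,c_0(v))=o(n)$. By Lemma \ref{cells} and $\hex=0$,
$$H(O_v|c_0(v))\le H(O_v|Y)+I(v;Y|c_0(v))=o(n),$$
and therefore
$$H(c_0(v)|O_v)=H(c_0(v))-H(O_v)+o(n)\le(d\chi-h_O)k+o(n).$$
With \eqref{spread}, we conclude that
\begin{align*}
I(S;Y+S|\Lambda,O_v)&\ge H([S]\,|\,\Lambda)-H\big([S]\,\big|\,Y+S,c_0(v)\big)-H(c_0(v)|O_v)\\
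&\ge h_Ok-3dl-o(n)\ \ge\ h_O\beta n/2-o(n).
\end{align*}
Since $h_O>0$, this contradicts \eqref{KVineq}. Hence $h=h_F$, and Theorem \ref{T2} is proved.\qed

\section{Proof of Theorem \ref{T1}}\label{proof1}

The series $Z_\infty$ converges a.s.\ because $\rho_1\cdots\rho_n$ decays exponentially. Let $\Gamma$ be generated by the finitely many values of $\Psi_n$, and let $\mu$ be the law of $\Psi_{1:\tau(i)}$ under $\Prob_i$. We have $|\Psi_{1:\tau(i)}|\le\tau(i)$ and $\Erw_i\tau(i)=1/\pi_i$. The occupation measure formula gives $\chi(\mu)=\chi/\pi_i$. A common fixed point of $\supp\mu$ would make $Z_\infty$ constant. Thus \eqref{standing} holds, and $\nu=\nu_i$.

Let $N=\lfloor\pi_in\rfloor$. The maps $\Psi_{1:n}$ and $\Psi_{1:\tau_N(i)}$ differ by a factor of word length at most $|\tau_N(i)-n|$, whose mean is $o(n)$. By \eqref{growth}, their entropies differ by $o(n)$, and so do those of their rotation parts. Hence the limits in \eqref{rates} exist, with $h(\mu)=h/\pi_i$ and $h_O(\mu)=h_O/\pi_i$.

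If $\nu$ is absolutely continuous, then $d\chi(\mu)=h_F\le h(\mu)$ by Lemma \ref{basic}(b). If $\nu$ is singular, then Theorem \ref{T2} and Lemmas \ref{basic}(c) and \ref{cells} give $h_O(\mu)\le h_F\le d\chi(\mu)$. In the algebraic case they also give $h(\mu)=h_F\le d\chi(\mu)$. By Lemma \ref{basic}(a), this proves (a)--(c) for $\nu_i$.

Under $\Prob_j$, we have $Z_\infty=\Psi_{1:\tau(i)}(Z')$, where $Z'$ has law $\nu_i$ and is independent of $\Psi_{1:\tau(i)}$. So $\nu_j$ is a countable mixture of images of $\nu_i$ under similarities, and it has the same type.\qed

\section{Appendix}

\begin{Lemma}\label{atoms}
For every $\kappa>0$ there is $p>0$ such that the following holds for large $n$. Let $Q$ and $\mathbf c$ be functions of $w$ with $H(Q|\mathbf c)\ge N\ge\kappa n$. Then there is a set $W$ of short words with $\Prob(w\in W)\ge p$ such that all atoms of $Q$, given $\mathbf c$ and $w\in W$, are at most $2^{-N/3}$.
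\end{Lemma}

\begin{proof}
The variable $Y=-\log\Prob(Q|\mathbf c)$ lies between $0$ and $-\log\Prob(w)$, so $Y/n$ is uniformly integrable. Since $\Erw[Y;Y\ge N/2]\ge\kappa n/2$, the set $W_0$ of short words with $Y\ge N/2$ has probability at least $2p$ for some $p=p(\kappa)>0$. Obtain $W$ from $W_0$ by discarding the values of $\mathbf c$ with $\Prob(W_0|\mathbf c)<p$. Then $\Prob(W)\ge p$, and the conditional atoms are at most $2^{-N/2}/p$.
\end{proof}

\begin{Lemma}\label{product}
If $\sigma_1,\dots,\sigma_k$ have costs $I_1,\dots,I_k$, then $\omega=\sigma_k*\dots*\sigma_1$ satisfies
$$\sum_\gamma\omega(\gamma)\Aff(\gamma\nu,\nu)\ge2^{-(I_1+\dots+I_k)}.$$
\end{Lemma}

\begin{proof}
Let $\sigma=\sum_\lambda p_\lambda\check\theta_\lambda*\theta_\lambda$. Put $\nu_\lambda=\sum_\gamma\theta_\lambda(\gamma)\gamma\nu$ and $r_{\lambda,\gamma}=d(\gamma\nu)/d\nu_\lambda$. Starting from $X\sim\nu$, make the following step. Draw $\lambda\sim p$ and $\gamma\sim\theta_\lambda$, and put $Y=\gamma X$. Then draw $\gamma'$ with probability $\theta_\lambda(\gamma')r_{\lambda,\gamma'}(Y)$, and put $X'=\gamma'^{-1}Y$. The law of $(\lambda,\gamma,\gamma',Y)$ is
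$$p_\lambda\,\theta_\lambda(\gamma)\,\theta_\lambda(\gamma')\,r_{\lambda,\gamma}(y)\,r_{\lambda,\gamma'}(y)\,\nu_\lambda(dy),$$
which is symmetric in $\gamma$ and $\gamma'$. Hence $X'\sim\nu$, the step is reversible, and both $\log r_{\lambda,\gamma}(Y)$ and $\log r_{\lambda,\gamma'}(Y)$ have mean equal to the cost of $\sigma$.

Make such steps for $\sigma_1,\dots,\sigma_k$ in turn, starting from $X_0\sim\nu$. They lead to $X_k=\bar\gamma X_0$, where $\bar\gamma=\gamma_k'^{-1}\gamma_k\cdots\gamma_1'^{-1}\gamma_1$. Let $P$ be the joint law of $X_0$ and all the labels $(\lambda_t,\gamma_t,\gamma_t')$. Let $m$ be the product of the laws $p_\lambda\theta_\lambda(\gamma)\theta_\lambda(\gamma')$ of the $k$ steps. Under $m$, the element $\bar\gamma$ has law $\omega$.

With respect to $P_1=m\otimes\nu$, the law $P$ has density $f_1=\prod_tr_{\lambda_t,\gamma'_t}(Y_t)$. By reversibility, with respect to $P_2=m(d\,\text{labels})\,(\bar\gamma^{-1}\nu)(dx_0)$ it has density $f_2=\prod_tr_{\lambda_t,\gamma_t}(Y_t)$. Jensen's inequality now gives
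$$\sum_\gamma\omega(\gamma)\Aff(\gamma\nu,\nu)=\Aff(P_1,P_2)\ge\Erw_P\,(f_1f_2)^{-1/2}\ge2^{-(I_1+\dots+I_k)}.\qedhere$$
\end{proof}

\end{document}
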